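# Weil II for real quadratic fields: the weights of finite quantum dilogarithm sums

Claude

*Autonomous unpublished manuscript*

**Abstract.** Garoufalidis, Radchenko and Wheeler conjectured that sums of finite quantum dilogarithms obey analogues of the Weil conjectures. We prove rationality and integrality of weights for these sums in any number of variables, and purity for nondegenerate sums in one variable. It follows that the Stark units of real quadratic fields equidistribute on the unit circle, and that the conjectured Weil-type formula for the finite TQFT holds for every closed oriented 3-manifold. The proof develops a trace formula and a theory of weights for $q$-difference modules with a Frobenius structure.

## 1. Introduction

Let $\gamma\in\mathrm{SL}_2(\mathbb Z)$ have trace $>2$ and, after conjugation, positive lower left entry. Write $\gamma\binom\tau1=\varepsilon\binom\tau1$ with $\varepsilon>1$. Put $\mathbf e(z)=e^{2\pi iz}$ and
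$$L=\mathbb Z+\mathbb Z\tau,\qquad G_n=(\varepsilon^n-1)^{-1}L/L,\qquad N_n=|G_n|=(\varepsilon^{n/2}-\varepsilon^{-n/2})^2 .$$

Radchenko and Wheeler [RW1] attach to $\gamma^n$ the *finite quantum dilogarithm* $F_n=F^+_{\gamma^n}:G_n\to\mathbb C^\times$ and a Gaussian $\langle\cdot\rangle_n$ with values in the roots of unity. The pairing $\langle u;b\rangle_n=\langle u+b\rangle_n/\langle u\rangle_n\langle b\rangle_n$ is a nondegenerate bicharacter, and
$$F_n(0)=\varepsilon^{n/2},\qquad F_n(u)F_n(-u)\langle u\rangle_n=1\quad(u\ne0).\tag{1}$$
Up to normalisation, the numbers $\langle u\rangle_nF_n(u)^2$ are the Stark units of $\mathbb Q(\tau)$.

Throughout, $\sigma$ denotes any element of $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ with $\sigma\varepsilon=\varepsilon^{-1}$. Our arithmetic input is the following theorem of Radchenko and Wheeler ([RW2]; see [GRW, §1.2]).

**(S)** *For $u\neq0$, the number $F_n(u)$ is an algebraic unit and $|\sigma F_n(u)|=1$.*

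A *hypergeometric function* $f=(f_n)$ of $u\in G_n^m$ is a finite product of factors $F_n(v\cdot u+a)$ and $\langle v\cdot u+a\rangle_n^{\pm1}$, with $v\in\mathbb Z^m$ and *shifts* $a\in G_1$. The sums
$$S_n(f)=N_n^{-m/2}\sum_{u\in G_n^m}f_n(u)$$
are the finite analogues of $m$-dimensional state integrals. Call an algebraic unit $\lambda$ a *Weil unit* if $|\sigma\lambda|\in\varepsilon^{\frac12\mathbb Z}$ for every $\sigma$.

### Previous results

For $f=\langle u\rangle^AF(u)^B$ with $B>0$ and $A\ne0,B$, Garoufalidis, Radchenko and Wheeler [GRW, Theorem 1.2] proved that $S_n(f)=\sum\lambda^n$. Here $\lambda$ runs over the eigenvalues of a quantum modular cocycle $\Omega_{A,B,\gamma}(\tau)$. They showed that these eigenvalues are units with
$$\varepsilon^{-1/2}\le|\sigma\lambda|\le\varepsilon^{1/2},$$
which comes from the trivial bound on the sum. They conjectured that $|\sigma\lambda|=1$, and that the eigenvalues of general quantum modular cocycles are Weil units (Conjecture 1.1).

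They also conjectured a power-sum formula for the Turaev–Viro invariants built from $F_n$ (Conjecture 1.6). They proved it for $S^1\times\Sigma_g$ and the figure-eight knot complement, and tested it on some lens spaces and the Poincaré sphere.

### New results

**Theorem A.** *For every hypergeometric function $f$, in any number of variables, there are finite multisets $\Lambda^\pm$ of Weil units such that*
$$S_n(f)=\sum_{\lambda\in\Lambda^+}\lambda^n-\sum_{\lambda\in\Lambda^-}\lambda^n\qquad(n\ge1).$$
*If all shifts vanish, the cardinalities $|\Lambda^\pm|$ can be taken independent of $\gamma$.*

**Theorem B.** *Let $B\ge0$ and $A\ne0,B$ be integers, and let $b,a_1,\dots,a_B\in G_1$. Put $r=\max(A,B,B-A)$. There are algebraic units $\lambda_1,\dots,\lambda_r$ with $|\sigma\lambda_i|=1$ for every $\sigma$, such that*
$$N_n^{-1/2}\sum_{u\in G_n}\langle u\rangle_n^A\langle u;b\rangle_n\prod_{j=1}^BF_n(u+a_j)=\sum_{i=1}^r\lambda_i^n\qquad(n\geq 1).$$
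*In particular, every eigenvalue $\lambda$ of $\Omega_{A,B,\gamma}(\tau)$ satisfies $|\sigma\lambda|=1$.*

**Corollary C.** *Let $H\ne\{0\}$ be a coset of a subgroup of $G_1$. The conjugate Stark units $\sigma(\langle u\rangle_1F_1(u)^2)$, $u\in H\smallsetminus0$, have discrepancy $O(N_1^{1/4}|H|^{-1/2})$ on the unit circle, with an absolute constant. For $H=G_1$ they therefore equidistribute as $\operatorname{tr}\gamma\to\infty$, uniformly in the field.*

**Theorem D.** *Let $X$ be a closed connected oriented 3-manifold, and let $Z^{\rm red}_\gamma(X)=Z_\gamma(X)/Z_\gamma(S^3)$ be its Turaev–Viro invariant from [GRW]. There are multisets $\Lambda^\pm$ of Weil units, with cardinalities independent of $\gamma$, such that*
$$Z^{\rm red}_{\gamma^n}(X)=\sum_{\lambda\in\Lambda^+}\lambda^n-\sum_{\lambda\in\Lambda^-}\lambda^n\qquad(n\ge1).$$
*Moreover, $|\Lambda^+|-|\Lambda^-|$ equals $|H_1(X,\mathbb Z)|^2$ if this group is finite, and $0$ otherwise.*

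Conjecture 1.6 of [GRW] also asks for a cocycle attached to $X$ that is holomorphic in $\tau$. We do not construct one. Our eigenvalues come from cohomology groups defined at the fixed point $\tau$.

The trace formula below uses nuclear operators in the manner of Dwork, Monsky [Mo] and Ruelle [Ru]. The weight arguments adapt Deligne [D, §§1.5, 1.8], Laumon's Fourier method [La], and the use of Plancherel's formula in [KW].

## 2. Frobenius modules

### 2.1. Holonomic modules

Put $q=\mathbf e(\tau)$, which is transcendental by the Gelfond–Schneider theorem. Let $R_m=\mathbb C[x_1^{\pm1},\dots,x_m^{\pm1}]$. Let $\mathbb T_m$ be obtained by adjoining commuting invertible $y_1,\dots,y_m$ with $y_ix_j=q^{\delta_{ij}}x_jy_i$. We omit the index when $m=1$.

We use Sabbah's theory of holonomic $\mathbb T_m$-modules ([Sa]; see [GL, §4]).

- Holonomic modules have finite length, and finite rank over $\mathbb C(x_1,\dots,x_m)$.
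- They are stable under subquotients, extensions, $\otimes_{R_m}$, rescaling of the variables, monomial pull-backs, and $(x_j,y_j)\mapsto(y_j,x_j^{-1})$.
- For $m=1$, holonomic means finitely generated and of finite rank. For $m=0$ it means finite-dimensional.

The references work over a field $k(q)$. Their results apply here because $\mathbb C$ is algebraic over such a field, so a finitely generated module descends to a finite extension of it.

In particular, the cokernel of $x_m-c$ or of $y_m-1$ is holonomic over $\mathbb T_{m-1}$. So is the kernel $K$ of $y_m-1$, since it is the cokernel of $y_m-1$ on the submodule $\bigoplus_jx_m^jK$. Hence the Koszul cohomology of any set of the operators $y_j-1$ is holonomic in the remaining variables.

### 2.2. Frobenius structures

Define a sheaf $\mathcal E_m$ on $\mathbb R^m$ as follows. Its sections over $U$ are the holomorphic functions on $U+i\mathbb R^m$ that satisfy a bound $Ce^{C|\operatorname{Im}z|}$ over each compact subset of $U$. It is an $R_m$-algebra through $x_j=\mathbf e(z_j)$.

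For a $\mathbb T_m$-module $M$ put $\widetilde M=\mathcal E_m\otimes_{R_m}M$. This sheaf is $L^m$-equivariant: translation by $\ell=k+j\tau$, with $k,j\in\mathbb Z^m$, acts by
$$T_\ell(h\otimes s)=h(z+\ell)\otimes y^js.$$
Let $\Gamma_m$ be the group of maps $g(z)=\varepsilon^{-n}z+\ell$ with $\ell\in L^m$. We call $n$ the degree of $g$.

**Definition.** A *Frobenius module* is a holonomic $M$ together with an extension of this structure to a $\Gamma_m$-equivariant $\mathcal E_m$-module structure on $\widetilde M$. We write $g^*$ for the action of $g$, and $\phi$ for the action of $z\mapsto z/\varepsilon$.

Frobenius modules admit tensor products, and pull-backs along $z\mapsto v\cdot z+a$ for $a\in(\varepsilon-1)^{-1}L$. Multiplying $\phi$ by a constant gives a *constant twist*. *Passing to a power* means replacing $\gamma$ and $\phi$ by $\gamma^k$ and $\phi^k$. The points of $\bigcup_nG_n\subset\mathbb C/L$ are called *periodic*, and we denote their lifts to $\mathbb C$ by the same letters.

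Each $a\in G_n^m$ is fixed by a unique $g$ of degree $n$. If $M$ is flat over $R_m$, let $t_M(n,a)$ be the trace of $g^*$ on the fibre of $M$ at $x=\mathbf e(a)$. It depends only on $a$ modulo $L^m$. The eigenvalues of $g^*$ on this fibre are the *local eigenvalues*.

Now let $m=1$. Then $\mathcal E$ is flat over $R$, so Frobenius modules form an abelian category. The $R$-torsion submodule is a subobject. For $a\in\mathbb C$ put $M_a=\mathcal O_a\otimes_RM$, where $\mathcal O_a$ is the ring of holomorphic germs.

Choose a finitely generated $R$-submodule $M^0$ of full rank that generates $M$, and put $M^k=\sum_{|j|\le k}y^jM^0$. Then $M^{k+1}/M^k$ is a quotient of $y^k(M^1/M^0)\oplus y^{-k}(M^1/M^0)$, whose support eventually avoids any given point. So $M_a=M^k_a$ for large $k$.

For arbitrary $M$ in one variable, define
$$t_M(n,a)=\operatorname{tr}\big(g^*\mid M_a/(z-a)M_a\big)-\varepsilon^{-n}\operatorname{tr}\big(g^*\mid\ker(z-a)\big).$$
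This is additive in exact sequences.

If $M$ is torsion, then $\widetilde M(I)=\bigoplus_{\operatorname{Re}a\in I}M_a$ for compact intervals $I$, and $t_M(n,a)=(1-\varepsilon^{-n})\operatorname{tr}(g^*\mid M_a)$. Its support consists of finitely many $L$-orbits. They are permuted by $\varepsilon$, so they are periodic.

Finally, put $\ell_j=j\tau-\lfloor j\tau\rfloor\in[0,1)$. The coefficient of $\tau$ in $\ell\in L$ is $(\ell-\ell')/(\tau-\tau')$, where $'$ is Galois conjugation. Therefore
$$\text{the coefficient of }\tau\text{ in }\varepsilon^{\pm1}\ell_j\text{ is }\varepsilon^{\mp1}j+O(1).\tag{2}$$

### 2.3. The quantum dilogarithm as a trace function

Let $\mathcal R=\mathcal E\otimes_R\mathbb C(x)$. Its sections are the meromorphic functions that have, over each compact interval, finitely many poles and exponential growth for large $|\operatorname{Im}z|$.

In the notation of [RW1], put $\Phi(z)=\mu_\gamma\Phi_{\gamma,1,1}(z;\tau)$, where $\mu_\gamma$ is the eta multiplier. We recall three facts from [RW1, §§1–2].

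- Up to a constant, $\Phi$ is a finite product of translates of Faddeev's function $D$ with periods $1$ and $\varepsilon$. This function is a unit of $\mathcal R$, and $D(z-1)=(1-\mathbf e(z/\varepsilon))D(z)$.
- $\Phi$ satisfies the difference equations of the formal quotient $p(z/\varepsilon)/p(z)$, where $p=1/(qx;q)_\infty$. Also $\Phi(0)=\varepsilon^{-1/2}$.
- The function attached to $\gamma^n$ is $\prod_{0\le k<n}\Phi(z/\varepsilon^k)$.

Accordingly, let $p$ be a symbol with $yp=(1-qx)p$, and put
$$\mathsf F=\bigcup_{k\ge0}R\,y^{-k}p\subset\mathbb C(x)p,\qquad\phi p=\Phi p.$$
The second fact says that this defines a $\Gamma_1$-action on $\mathcal Rp$. The module $\mathsf F$ is stable under it by Lemma 4 below, whose proof is independent of this example.

The fibre of $\mathsf F$ at $0$ is spanned by $p/(1-x)$, so $t_{\mathsf F}(1,0)=\varepsilon^{1/2}$. For $a\ne0$ in $G_1$, write $a/\varepsilon-a=\ell=u_1\tau+u_2$. The map $(z-\ell)/\varepsilon$ fixes $a+\ell$, and it acts on the fibre there by
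$$\Phi(a)/(q\mathbf e(a);q)_{u_1}=\mu_\gamma\Phi_{\gamma,u_1+1,1}(a;\tau)=\mu_\gamma\Phi_{\gamma,u_1,0}(a;\tau).$$
This is the definition of $F_1(a)$ in [RW1, (2)]. By the third fact, $t_{\mathsf F}(n,\cdot)=F_n$ for all $n$.

Put $\vartheta=(1-x)/(p(z)p(-z))$, so that $y\vartheta=-x^{-1}\vartheta$. By [RW1, Proposition 1], $\phi\vartheta=\mathbf e(Q(z))\vartheta$ for a real quadratic polynomial $Q$ with $Q(0)=0$. Thus $\Theta=R\vartheta$ is an invertible Frobenius module. By (1), its trace function is $\langle\cdot\rangle_n$.

Pull-backs and tensor products now give, for every hypergeometric $f$, a Frobenius module $M_f$ with trace function $f$. It is an increasing union of free $R_m$-modules of rank one, so it is flat. In particular, $\langle u;b\rangle$ is the trace function of the free module on a generator $e$ with
$$ye=x_0^{-1}e,\qquad y_0e=x^{-1}e,\tag{3}$$
where the variables with index $0$ belong to $b$.

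### 2.4. Direct images

Let $H^i(M)$ be the Koszul cohomology of all the operators $y_j-1$ on $M$. It is finite-dimensional.

**Lemma 1.** *Let $M$ be a Frobenius module that is flat or in one variable. Then $\phi$ acts on $H^i(M)$, compatibly with long exact sequences. Put*
$$\chi_n(M)=\sum_i(-1)^i\operatorname{tr}(\phi^n\mid H^i(M)).$$
*Suppose that $M$ is flat, in variables $z_0,\dots,z_m$. Then the Koszul cohomology modules $\mathcal H^i$ of $y_1-1,\dots,y_m-1$ are Frobenius modules in $z_0$, and*
$$\chi_n(M)=\sum_i(-1)^i\chi_n(\mathcal H^i),\qquad\sum_i(-1)^it_{\mathcal H^i}(n,a)=\chi_1(M|_a).\tag{4}$$
*Here $M|_a=M/(x_0-\mathbf e(a))M$ is regarded as a Frobenius module for $\gamma^n$.*

*Proof.* We first show that the derived direct image of $\mathcal E_{k+1}$ under $\mathbb R^k\times\mathbb R/\mathbb Z\to\mathbb R^k$ is $\mathcal E_k[x^{\pm1}]$. In degree $0$ this follows from Cauchy's estimates.

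By proper base change, a class in degree $1$ is represented by germs $h$ at finitely many cut points $c$ of the circle. For one such germ put $P(z)=\cos^{2s}\pi(z-c)$ with $s$ large. Treating the other variables as parameters, set
$$h_1(z)=P(z)\int_{c+i\mathbb R}\frac{h(\zeta)\,d\zeta}{P(\zeta)\,(\mathbf e(\zeta-z)-1)}\qquad(c<\operatorname{Re}z<c+1).$$
Moving the contour slightly extends $h_1$ to a section of $\mathcal E$ near $[c,c+1]$. The residue theorem gives $h_1(z+1)-h_1(z)=h(z)$ near $c$. So the class vanishes.

Let $\pi$ be the projection that forgets $m$ of the variables and leaves at most one. Consider the functor $\pi_+\mathcal V=(\pi_*\mathcal V)^{L^m}$ on equivariant sheaves. We compute its derived functors by taking first $\mathbb Z^m$-invariants and then $(\tau\mathbb Z)^m$-invariants.

By the computation above and the projection formula, the first step turns $\widetilde M$ into $M$, tensored with $\mathcal E$ in the remaining variable. The second step gives the Koszul complex. Hence $R^i\pi_+\widetilde M$ is $H^i(M)$ or $\widetilde{\mathcal H^i}$. The quotient of $\Gamma$ by $L^m$ acts on it by functoriality.

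The Leray spectral sequence gives the first formula in (4). Multiplication by $z_0-a$ is injective on $\widetilde M$, with cokernel $\widetilde{M|_a}$. Applying $R\pi_+$ gives
$$0\to\mathcal H^i_a/(z_0-a)\mathcal H^i_a\to H^i(M|_a)\to\ker(z_0-a\mid\mathcal H^{i+1}_a)\to0.\tag{5}$$
This is equivariant once the action on the last term is multiplied by $\varepsilon^{-n}$. The second formula follows. ∎

## 3. The trace formula

Put $d_n=\varepsilon^{-n}-1=-\varepsilon^{-n/2}\sqrt{N_n}$.

**Theorem 2.** *Let $M$ be a Frobenius module in $m$ variables, flat if $m>1$. Then*
$$\sum_{a\in G_n^m}t_M(n,a)=d_n^m\,\chi_n(M).$$

By (4) and induction, it suffices to treat $m=1$. Passing to a power and using additivity, we may assume that $n=1$ and that $M$ is torsion or torsion-free. Put $V=\widetilde M(\mathbb R)$.

Let $\mathcal L$ be an operator on a vector space and let $\lambda\neq0$. We say that $\lambda$ has *multiplicity* $\nu<\infty$ if $\mathcal L-\lambda$ is nilpotent on a stable subspace of dimension $\nu$ and bijective on the quotient.

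**Lemma 3.** *Let $\mathcal L=\sum_gc_g\,g^*$ act on $V^s$, where the sum is finite, the $g$ have degree one, and the $c_g$ are constant matrices. Then every $\lambda\ne0$ has a finite multiplicity $\nu(\lambda)$, and*
$$\sum_\lambda\nu(\lambda)\lambda=\frac1{1-\varepsilon^{-1}}\sum_g\operatorname{tr}(c_g)\,t_M(1,a_g),$$
*where $a_g$ is the fixed point of $g$. The left side converges absolutely.*

*Proof.* We use the following principle twice. Suppose that $j:W'\to W$ commutes with $\mathcal L$. Suppose also that every solution $h\in W$ of $(\mathcal L-\lambda)h=j(h_0)$ lifts uniquely to a solution in $W'$ of $(\mathcal L-\lambda)h=h_0$. Then a finite multiplicity on $W$ is also the multiplicity on $W'$. Indeed, $j$ identifies the kernels of all powers of $\mathcal L-\lambda$, and surjectivity modulo these kernels lifts.

Choose $I=[-\rho,\rho]$ so large that each $g$ maps $I$ into its interior. Put $W=\widetilde M(I)^s$. Iterating
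$$h=\lambda^{-1}(\mathcal Lh-h_0)\tag{6}$$
extends a solution uniquely from $I$ to $\mathbb R$. So we may replace $V^s$ by $W$.

Now $W$ is the union of the spaces $W_k=\widetilde{M^k}(I)^s$. For each of the finitely many generators $e$ of $M^0$, the section $g^*e$ lies in some $\widetilde{M^C}$ over $I+[0,\varepsilon]$. Also
$$g^*y^je=g^*T_{\ell_j}e=T_{\varepsilon\ell_j}g^*e.$$
By (2), it follows that $g^*W_k\subset W_{k/\varepsilon+C'}$ for a constant $C'$. For large $k$, therefore, $W_k$ is stable and $\mathcal L$ is locally nilpotent on $W/W_k$. So we may replace $W$ by $W_k$. We also take $k$ so large that $M^k_{a_g}=M_{a_g}$ for all $g$.

If $M$ is torsion, then $W_k$ is a finite sum of finite-dimensional stalks. Only the stalk at $a_g$ contributes to the trace of $g^*$, and the formula follows.

If $M$ is torsion-free, then $M^k$ is free over $R$. In a basis, $g^*h=A_g\cdot(h\circ g)$ with $A_g$ a matrix over $\mathcal E(I)$. On the Hardy space of the disc $|z|<\rho$, this operator is of trace class with trace $\operatorname{tr}A_g(a_g)/(1-\varepsilon^{-1})$; see [Ru]. Lidskii's theorem gives the formula on that space.

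It remains to apply the principle to the map from $W_k$ to the Hardy space. Equation (6) continues a solution holomorphically to a slightly larger vertical strip over $I$. Let $\mathfrak m(Y)$ be its supremum there for $|\operatorname{Im}z|\le Y$. Then
$$\mathfrak m(Y)\le Ce^{CY}(1+\mathfrak m(Y/\varepsilon)).$$
Iterating gives $\mathfrak m(Y)\le C''e^{C''Y}$, so the solution lies in $W_k$. ∎

*Proof of Theorem 2.* By the proof of Lemma 1, $V^{\mathbb Z}=M$ and $H^1(\mathbb Z,V)\subset H^1(\mathbb R/\mathbb Z,\widetilde M)=0$. Hence $H^i(M)=H^i(L,V)$, compatibly with $\phi$.

Compute $H^i(L,V)$ with the Koszul complex $V\to V^2\to V$. Lift the automorphism $\varepsilon^{-1}$ of $L$ to the Koszul resolution of $\mathbb Z$. This represents $\phi$ by a chain map $\mathcal L_i=\sum_gc_{i,g}\,g^*$, with integer matrices $c_{i,g}$ that do not depend on the $\Gamma_1$-module $V$. The generalised $\lambda$-eigenspaces form a subcomplex that computes the $\lambda$-part of the cohomology. Lemma 3 therefore gives
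$$\chi_1(M)=\frac1{1-\varepsilon^{-1}}\sum_{a\in G_1}\kappa(a)\,t_M(1,a),\qquad\kappa(a)=\sum_{a_g\equiv a}\sum_i(-1)^i\operatorname{tr}c_{i,g}.$$

To find $\kappa$, let $\psi$ be a character of $G_1\cong L/(\varepsilon-1)L$. Apply the same chain map to the one-dimensional $\Gamma_1$-module on which an element $g$ of degree one acts by $\psi(a_g)$. Its Lefschetz number is $\sum_a\kappa(a)\psi(a)$. For $\psi\ne1$ this is $0$, because the cohomology of $L$ vanishes. For $\psi=1$ it is $2-\operatorname{tr}\gamma=-N_1$. Hence $\kappa=-1$. ∎

## 4. Generic fibres and minimal models

Sections 4–6 concern one variable. A *difference module* is a finite-dimensional $\mathbb C(x)$-space $E$ with a bijective $q$-semilinear map $y$. A *generic module* is a difference module with a compatible $\Gamma_1$-structure on $\widetilde E=\mathcal R\otimes E$. Each Frobenius module $M$ has a generic fibre $E=\mathbb C(x)\otimes M$. If $M$ is torsion-free, we call it a *model* of $E$.

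Choose a basis $\mathbf b$ of $E$. For $a\in\mathbb C$, the lattice $\mathcal O_a\,y^j\mathbf b$ becomes constant as $j\to\pm\infty$. Call the two limits $\Lambda_a^\pm$. They do not depend on $\mathbf b$, since two bases give the same lattice at all but finitely many points modulo $\mathbb Z$. They agree outside finitely many $L$-orbits, and they are compatible with exact sequences, tensor products and duals.

Thus $\omega(E)=\Lambda_0^+/z\Lambda_0^+$ is a fibre functor. It makes both difference modules and generic modules into neutral Tannakian categories over $\mathbb C$.

**Lemma 4.** *For a generic module $E$ we have $g^*\Lambda^\pm_{ga}=\Lambda^\pm_a$. The module*
$$E^{\min}=\{e\in E:\ e\in\Lambda_a^++\Lambda_a^-\text{ for all }a\}$$
*is a model with stalks $\Lambda_a^++\Lambda_a^-$, and it is contained in every model. If $E$ is simple as a difference module, then $E^{\min}$ is a simple $\mathbb T$-module.*

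*Proof.* The first claim is clear for translations. The matrix of $\phi$ in the basis $\mathbf b$ is invertible over $\mathcal R$. So it is holomorphic and invertible at all but finitely many points of the bounded set $\{a+\ell_j\}$. Transport this back to $a$ and use (2). This proves the claim for $\phi$.

For all but finitely many $a$ modulo $\mathbb Z$, the lattice $\mathcal O_a\mathbf b$ equals $\Lambda_a^+$ or $\Lambda_a^-$. Clearing denominators shows that $E^{\min}$ has the stated stalks. Hence $\widetilde{E^{\min}}$ is cut out of $\widetilde E$ by the same local conditions, and so it is $\Gamma_1$-stable.

Any $\mathbb T$-submodule that spans $E$ contains all translates $y^j\mathbf b$ of some basis. It therefore contains $E^{\min}$. This gives finite generation and the remaining claims. ∎

Suppose that $ye=P(x)e$ for a nonzero Laurent polynomial $P$. Then $\bigcup_kRy^{-k}e$ has stalks $\Lambda_a^-\supset\Lambda_a^+$, so it is the minimal model. This applies to $\mathsf F$, for which $\Lambda_0^+=\mathcal O_0p$ and $\Lambda_0^-=z^{-1}\mathcal O_0p$.

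Any two models agree at *almost all* periodic points, meaning all but finitely many modulo $L$. So $t_E$ and the local eigenvalues of $E$ are defined at almost all periodic points.

**Lemma 5.** *After passing to a power, every generic module has a filtration whose quotients are simple as difference modules.*

*Proof.* We first show that $\phi$ permutes the difference submodules. Let $E'\subset E$ have rank $k$, and let $e$ span $\bigwedge^kE'$. Then $T_{1/\varepsilon}e=P(x)e$ for a rational function $P$, so $T_1\phi e=P(\mathbf e(z/\varepsilon))\,\phi e$.

There is a unit $h$ of $\mathcal R$ with $h(z+1)=P(\mathbf e(z/\varepsilon))h(z)$. To construct it, factor $P$. Use an exponential for the constant, $\mathbf e(z(z-1)/2\varepsilon)$ for the factor $x$, and a translate of $D^{-1}$ for each factor $1-cx$.

Then $\phi e/h$ is $1$-periodic, so it lies in $\bigwedge^kE$. It satisfies the Plücker relations, and so defines a subspace $E''$ with $\widetilde{E''}=\phi\widetilde{E'}$. This subspace is $y$-stable because $\phi$ normalises $L$.

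Through $\omega$, the difference submodules correspond to the subspaces of $\omega(E)$ that are stable under the difference Galois group. The nonzero ones of least dimension form a projective variety, which is stable under $\phi\in\mathrm{GL}(\omega(E))$. By Borel's fixed point theorem, a power of $\phi$ fixes one of them. Now induct on the rank. ∎

## 5. Weights

Extend $\sigma$ to an automorphism $\iota$ of $\mathbb C$. An eigenvalue $\alpha$ of an element of degree $n$ has *weight* $w$ if $|\iota\alpha|=\varepsilon^{nw/2}$. For example, $\varepsilon^n$ has weight $-2$.

A generic module, or any of its models, is *pure of weight $w$* if its local eigenvalues have weight $w$ at almost all periodic points. Purity can be checked after passing to a power. A constant twist can shift the weight by any real number. By (S), the modules $\mathsf F$ and $\Theta$ are pure of weight $0$. If $E$ is pure of weight $0$, then $\overline{\iota t_E}=\iota t_{E^\vee}$ almost everywhere.

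A *power sum* is a sequence $s_n=\sum m_\alpha\alpha^n$ with finitely many nonzero $m_\alpha\in\mathbb Z$. Its *roots* are the $\alpha\in\mathbb C^\times$ with $m_\alpha\ne0$. It is *effective* if all $m_\alpha\ge0$. We write $\varrho(s)=\limsup|s_n|^{1/n}$, which is the largest modulus of a root. If all roots of largest modulus have $m_\alpha<0$, then $s$ cannot be a nonnegative sequence, by simultaneous Diophantine approximation.

Let $M$ be torsion-free, and let $\Sigma$ be a finite $\varepsilon$-stable set of periodic points. Theorem 2 gives
$$s_n:=\iota\sum_{a\in G_n\smallsetminus\Sigma}t_M(n,a)=(\varepsilon^n-1)(h_n^0-h_n^1)-l_n.\tag{7}$$
Here $h^i_n=\iota\operatorname{tr}(\phi^n\mid H^i(M))$, and $l_n$ is $\iota$ of the trace of $\phi^n$ on the sum of the fibres over $\Sigma$. These three power sums are effective. Note also that an eigenvector in $H^0(M)$ with eigenvalue $\alpha$ spans a rank-one submodule with trace function $\alpha^n$.

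**Lemma 6.** *We have $\varrho(l)\le\max(\varrho(s),\varepsilon\varrho(h^0))$. If $s_n\ge0$ for all $n$, then $\varrho(s)\le\varepsilon\varrho(h^0)$.*

*Proof.* Put $\varrho_1=\max(\varepsilon\varrho(h^1),\varrho(l))$. If $\varrho_1\le\varepsilon\varrho(h^0)$, both claims are clear. Otherwise the terms of modulus $\varrho_1$ dominate (7), and they all have negative sign. Then $\varrho(s)=\varrho_1$ and $s$ is not nonnegative. ∎

**Lemma 7.** *Let $M\neq0$ be torsion-free and pure of weight $w$.*

1. *At every periodic point, the local eigenvalues have weights in $w-\mathbb Z_{\ge0}$.*
2. *$\displaystyle\limsup_n\Big(\sum_{a\in G_n}|\iota t_M(n,a)|^2\Big)^{1/n}=\varepsilon^{w+1}$.*

*Proof.* Twist so that $w=0$, and let $E$ be the generic fibre.

(1) Let $\Sigma$ contain the given point $a$ and all exceptional points. For $M^{\otimes k}$ we have $\varrho(s)\le\varepsilon$ and $\varrho(h^0)\le1$. Lemma 6 gives $\varrho(l)\le\varepsilon$. So the local weights of $M$ are at most $2/k$ for every $k$, and hence at most $0$.

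For integrality, pass to a power so that $a\in G_1$, and put $\zeta=z-a$. Two $g^*$-stable lattices at $a$ are commensurable, so the eigenvalues on their fibres agree up to powers of $\varepsilon$. It therefore suffices to treat $\Lambda^+/\zeta\Lambda^+$.

Let $Q_k(E)$ be the image of $\Lambda^+\cap\zeta^k\Lambda^-$ in the fibre of $\Lambda^++\zeta^k\Lambda^-$. Choose a basis $e_i$ of $\Lambda^+$ such that the $\zeta^{-k_i}e_i$ form a basis of $\Lambda^-$. Then $Q_k(E)$ has basis $\{e_i:k_i=k\}$. This has two consequences. The $Q_k(E)$ are the graded pieces of the filtration of $\Lambda^+/\zeta\Lambda^+$ by the images of $\Lambda^+\cap\zeta^k\Lambda^-$. Also, $Q_0(E^\vee)=Q_0(E)^\vee$.

The space $Q_0(E)$ lies in the fibre of $E^{\min}$, and its dual lies in the fibre of $(E^\vee)^{\min}$. Both have weights at most $0$, so $Q_0(E)$ has weight $0$. Apply this to the tensor product of $E$ with the $(-k)$-th power of the generic fibre of $\mathsf F(z-a)$. Its $Q_0$ is $Q_k(E)\otimes p^{-k}$. The eigenvalue on $p$ is $\Phi(0)=\varepsilon^{-1/2}$, which has weight $1$. Hence $Q_k(E)$ has weight $k$.

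(2) The upper bound follows from (1). For the lower bound, apply (7) to $M\otimes(E^\vee)^{\min}$ with $\Sigma$ large. Then $s_n=\sum_{a\notin\Sigma}|\iota t_M(n,a)|^2$ is nonnegative and not identically zero. All roots of $h^0$ have modulus $1$, and $\varrho(l)\le1$.

Suppose that $\varrho(h^0-h^1)<1$. Then every root of $h^0$ cancels, so $h^1-h^0$ is effective. The dominant terms of (7) are then negative, which is impossible. Hence $\varrho(h^0-h^1)\ge1$, and (7) gives $\varrho(s)\ge\varepsilon$. ∎

**Lemma 8.** *Every generic module of rank one is pure.*

*Proof.* Write $ye=P(x)e$. Then $\Lambda_a^+=(z-a)^{k(a)}\Lambda_a^-$, where $k(a)$ is the total order of $P$ on $q^{\mathbb Z}\mathbf e(a)$. The function $k$ on $\mathbb C/L$ has finite support, and it is $\varepsilon$-invariant by Lemma 4. So its support is periodic.

Pass to a power and tensor with powers of translates of $\mathsf F$ to make $k=0$. A change of basis then makes $P$ a monomial, and tensoring with a power of $\Theta$ makes $P$ constant.

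Now $Re$ is the minimal model, so $\phi e=h(z)e$ with $h$ entire and nowhere zero. The group $L$ acts on $e$ by a character, so $h'/h$ is $L$-periodic. Since $L$ is dense in $\mathbb R$, we get $h=h(0)e^{cz}$. It follows that $h(0)^{-n}t_{Re}(n,a)$ is multiplicative in $a$. It is thus a character of the finite group $G_n$, and its values are roots of unity. ∎

**Proposition 9.** *Suppose that $\iota t_E(n,a)$ is real for all $n$ and all $a$ outside a finite set. Then every simple subquotient of the generic module $E$ is pure.*

*Proof.* We may assume that $E=\bigoplus E_i$ with the $E_i$ simple. For a simple $E'$, let $w(E')$ be the weight of $\det E'$ divided by the rank of $E'$. This is defined by Lemma 8.

We claim that every simple constituent $E'$ of $E_{i_1}\otimes\dots\otimes E_{i_k}$ has $w(E')=\sum_jw(E_{i_j})$. The Tannakian group of $E$ is reductive, and its centre acts by scalars on simple objects. For sufficiently divisible $K$, the character
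$$(\det E')^{K/\operatorname{rk}E'}\prod_j(\det E_{i_j})^{-K/\operatorname{rk}E_{i_j}}$$
is therefore trivial on the centre. Its differential is an invariant linear form on the Lie algebra that kills the invariant vectors, so it vanishes. The character thus has finite order, and so weight $0$. This proves the claim.

Put $w=\max_iw(E_i)$ and let $M$ be a model of $E$. For $M^{\otimes2k}$, with $\Sigma$ large and independent of $k$, every term of the sum in (7) is nonnegative. The claim gives $\varrho(h^0)\le\varepsilon^{kw}$. By Lemma 6, $\varrho(s)\le\varepsilon^{1+kw}$. The contribution of a single point is at most the whole sum, so every local weight outside $\Sigma$ is at most $w+1/k$. Letting $k\to\infty$ gives the bound $w$.

Fix $i$, and let $b$ be the total rank of the $E_j$ with $w(E_j)>w(E_i)$. By Newton's identities, $\bigwedge^{b+1}E$ also has real traces. The largest value of $w(\cdot)$ on its constituents is attained on
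$$E_i\otimes\bigotimes_{w(E_j)>w(E_i)}\det E_j.$$
The bound just proved shows that the local weights of $E_i$ are at most $w(E_i)$ almost everywhere. Their average is $w(E_i)$, so they all equal $w(E_i)$. ∎

## 6. The Fourier transform

Let $M$ be torsion-free. Tensor it with the module (3) and take the direct image to the $z_0$-line. The Koszul complex is $x_0^{-1}y-1$ acting on $M[x_0^{\pm1}]$. This map is injective. Its cokernel $\widehat M$ is the space $M$, with $x_0$ acting as $y$ and $y_0$ acting as $x^{-1}$. By Lemma 1 and Theorem 2, $\widehat M$ is a Frobenius module, and
$$\sum_{u\in G_n}t_M(n,u)\langle u;b\rangle_n=-d_n\,t_{\widehat M}(n,b).\tag{8}$$
If $M$ is a simple $\mathbb T$-module, then so is $\widehat M$.

**Proposition 10.** *Let $M$ be torsion-free, pure of weight $w$, and simple as a $\mathbb T$-module. If $\widehat M$ is torsion-free, then it is pure of weight $w-1$.*

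*Proof.* Twist so that $w=0$, and put $M'=(E^\vee)^{\min}$, where $E$ is the generic fibre of $M$. The difference
$$\delta_a(n)=\overline{\iota t_M(n,a)}-\iota t_{M'}(n,a)$$
vanishes outside a finite set $\Sigma$. Pass to a power so that $\Sigma\subset G_1$, and so that $\varepsilon$ and the roots of all the $\delta_a$ generate a torsion-free group $\Delta\subset\mathbb C^\times$. By (8),
$$(1-\varepsilon^n)\Big(\overline{\iota t_{\widehat M}(n,b)}-\iota t_{\widehat{M'}}(n,-b)\Big)=\sum_{a\in\Sigma}\delta_a(n)\,\iota\langle a;-b\rangle_n.\tag{9}$$

We claim that each $\delta_a$ is divisible by $1-\varepsilon^n$ as a power sum. Identify power sums with elements of the group ring $\mathbb Z[\mathbb C^\times]$. For $b\in G_1$ we have $\langle a;-b\rangle_n=\langle a;-b\rangle_1^n$. So (9) shows that $\sum_a[\iota\langle a;-b\rangle_1]\,\delta_a$ vanishes in $\mathbb Z[\mu_\infty\times\Delta/\varepsilon^{\mathbb Z}]$, where $\mu_\infty$ is the group of roots of unity. Map this ring to $\mathbb C[\Delta/\varepsilon^{\mathbb Z}]$ by treating roots of unity as scalars. Linear independence of the characters $b\mapsto\iota\langle a;-b\rangle_1$ shows that each $\delta_a$ maps to zero. This is the claim.

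Dividing (9) by $1-\varepsilon^n$ now gives
$$\overline{\iota t_{\widehat M}}=\iota(t_{M''}+t_{C_1}-t_{C_2}).$$
Here $M''$ is the pull-back of $\widehat{M'}$ by $-1$, and $C_1,C_2$ are sums of constant twists of the modules of the characters $b\mapsto\langle a;-b\rangle$. There is a module $C_2'$ of the same kind with $\iota t_{C_2'}=\overline{\iota t_{C_2}}$. Then $\widehat M\oplus M''\oplus C_1\oplus C_2'$ has real traces under $\iota$. By Proposition 9, the simple module $\widehat M$ is pure of some weight $w'$.

Plancherel's formula applied to (8) gives
$$(\varepsilon^n-1)^2\sum_b|\iota t_{\widehat M}(n,b)|^2=N_n\sum_u|\iota t_M(n,u)|^2.$$
By Lemma 7(2), $\varepsilon^2\varepsilon^{w'+1}=\varepsilon^2$. Hence $w'=-1$. ∎

**Theorem 11.** *If $M$ is torsion-free and pure of weight $w$, then the eigenvalues of $\phi$ on $H^i(M)$ have weights in $w+\mathbb Z$.*

*Proof.* We may pass to a power. By Lemma 5 and the long exact sequence, we may assume that the generic fibre $E$ is simple as a difference module.

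The quotient $M/E^{\min}$ is torsion, and by Lemma 7(1) its stalks have weights in $w+\mathbb Z$. A torsion module has $H^0=0$. By Theorem 2, its $H^1$ has the same weights as its stalks. So we may assume that $M=E^{\min}$, which is simple.

If $\widehat M$ is torsion-free, then (5) shows that $H^0(M)=0$ and that $H^1(M)$ is the fibre of $\widehat M$ at $0$. Apply Proposition 10 and Lemma 7(1).

Otherwise $y$ has an eigenvector $e$ in $M$, and $M=Re$. If the eigenvalue is not in $q^{\mathbb Z}$, the cohomology vanishes. If it is in $q^{\mathbb Z}$, we may take $ye=e$. Then $\phi e=\alpha e$ with $\alpha$ of weight $w$, and by Theorem 2 the eigenvalues on cohomology are $\alpha$ and $\varepsilon\alpha$. ∎

## 7. Proofs of Theorems A and B and Corollary C

### Proof of Theorem A

By Theorem 2,
$$S_n(f)=(-1)^m\varepsilon^{-mn/2}\chi_n(M_f),\tag{10}$$
so $S_n(f)$ is a power sum. We show by induction on $m$, for all $\gamma$ at once, that its roots have integer weights. For $m=0$ we have $f_n=f_1^n$, and the claim follows from (S) and (1). Let $m\ge1$.

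**Step 1: a generic family.** For $v\in\mathbb Z^m$ put
$$J(n,b)=d_n^{-m}\sum_{u\in G_n^m}f_n(u)\langle v\cdot u;b\rangle_n.$$
By Lemma 1 and Theorem 2, $J=\sum_i(-1)^it_{\mathcal H^i}$ for Frobenius modules $\mathcal H^i$ on the $z_0$-line. Let $Y=\mathbb C[y_1^{\pm1},\dots,y_m^{\pm1}]$. By (3), the generic fibre of $\mathcal H^i$ is
$$\operatorname{Tor}^Y_{m-i}(\mathbb C(x_0),M_f),\qquad y_j\mapsto x_0^{v_j}.$$

Choose a maximal $Y$-independent subset $\mathbf b$ of $M_f$. It is finite by §2.1. Choose $0\ne P\in Y$ that multiplies all the $x_j^{\pm1}\mathbf b$, and a finite set of generators of $M_f$, into $Y\mathbf b$. Let $Y'$ be obtained from $Y$ by inverting all $P(q^{k_1}y_1,\dots,q^{k_m}y_m)$ with $k\in\mathbb Z^m$. Then $Y'\mathbf b$ is stable under the $x_j^{\pm1}$ and contains the generators. So $Y'\otimes_YM_f=Y'\mathbf b$ is free.

Suppose that $v$ takes distinct values on the exponents of $P$. Then $Y\to\mathbb C(x_0)$ factors through $Y'$, and $\mathcal H^i$ is torsion for $i<m$.

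**Step 2: purity of the constituents.** By (S) and (1),
$$\overline{\iota F_n(u)}=\iota\big(\langle u\rangle_nF_n(-u)\big)$$
for all $u$, including $u=0$. So $\overline{\iota f}=\iota f^*$ for another hypergeometric function $f^*$.

The condition in Step 1 excludes finitely many hyperplanes. Choose a primitive $v$ such that Step 1 applies both to $(f,v)$ and to $(f^*,-v)$. The direct sum of the two modules $\mathcal H^m$ then has real traces almost everywhere. By Proposition 9, every simple constituent of every $\mathcal H^i$ is either torsion, or torsion-free and pure.

Each constituent has all its local weights in a single class $\beta\in\mathbb R/\mathbb Z$. For the pure ones this is Lemma 7(1). For a torsion module, the generalised eigenspaces in its stalks with weights in a given class form a subobject, so a simple one has a single class. Grouping the constituents by class, write $J=\sum_\beta J^\beta$.

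**Step 3: Fourier inversion.** Fix $c\in G_k$, and let $n$ run over the multiples of $k$. Put
$$\widehat J^\beta(n,c)=\sum_{b\in G_n}J^\beta(n,b)\langle-c;b\rangle_n.$$
This is a power sum in $n/k$ with weights in $\beta$. For torsion constituents that is immediate. For pure ones, apply Theorems 2 and 11 to their twists by the character $\langle-c;\cdot\rangle$. On the other hand,
$$\sum_\beta\widehat J^\beta(n,c)=\varepsilon^nd_n\cdot d_n^{-(m-1)}\sum_{v\cdot u=c}f_n(u).$$
Since $v$ is primitive, the last sum is a hypergeometric sum for $\gamma^k$ in $m-1$ variables. By induction the right side has integer weights.

Hence $\widehat J^\beta(n,c)=0$ for $\beta\ne0$. As $k$ and $c$ are arbitrary, Fourier inversion gives $J^\beta=0$ for $\beta\ne0$. So $\chi_n(M_f)=J(n,0)=J^0(n,0)$ has integer weights. This completes the induction.

**Step 4: the roots are units.** The numbers $N_n^{m/2}S_n(f)$ are algebraic integers by (S). The roots of this power sum are algebraic, since $\mathrm{Aut}(\mathbb C/\overline{\mathbb Q})$ preserves the finite set of them. They are integral, since the generating function has no pole in any open $p$-adic unit disc.

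Each root $\lambda$ of $S_n(f)$ is one of these roots times a power of $\varepsilon^{1/2}$, so it is an algebraic integer. Finally, $\iota\lambda\cdot\overline{\iota\lambda}\in\varepsilon^{\mathbb Z}$ shows that $\lambda$ is a unit.

If all shifts vanish, then $M_f$ comes from a module over $\mathbb Q(q)$ that does not depend on $\gamma$. Since $q$ is transcendental, the numbers $\dim H^i(M_f)$ do not depend on $\gamma$ either. Read off $\Lambda^\pm$ from (10), replacing each cancelling pair of eigenvalues by the pair $1,1$. ∎

### Proof of Theorem B

The module of the summand is $M=\bigcup_kRy^{-k}e$, where
$$ye=P(x)e,\qquad P=c\,x^{-A}\prod_{j=1}^B(1-q\,\mathbf e(a_j)x),\qquad c\ne0.$$
It is pure of weight $0$. By Lemma 4 and the remark after it, $M$ is simple. It is isomorphic to $\mathbb T/\mathbb T(y-P)$.

Regard $y-P$ as a Laurent polynomial in $x$. Since $A\ne0,B$, its two extreme coefficients are units of $\mathbb C[y^{\pm1}]$, and its extreme exponents differ by $r$. So $\widehat M$ is free of rank $r$ over $\mathbb C[x_0^{\pm1}]$.

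By Proposition 10, $\widehat M$ is pure of weight $-1$. Lemma 7(1), applied to $\widehat M$ and to its dual, shows that every fibre has weight exactly $-1$. By (8), the sum in the theorem equals $\varepsilon^{-n/2}t_{\widehat M}(n,0)$. Since $\varepsilon^{-1/2}$ has weight $1$, this is a sum of $r$ terms $\lambda_i^n$ of weight $0$. The $\lambda_i$ are units by Theorem A. ∎

### Proof of Corollary C

The indicator function of $H$ is an average of characters of $G_1$, with coefficients of modulus one. Apply Theorem B with $n=1$, $(A,B)=(k,2k)$ and all $a_j=0$. This gives
$$\Big|\sum_{u\in H\smallsetminus0}\sigma\big(\langle u\rangle_1F_1(u)^2\big)^k\Big|\le2k\sqrt{N_1}+1\qquad(k\ge1).$$
By the Erdős–Turán inequality, the discrepancy is $O(1/K+K\sqrt{N_1}/|H|)$ for every $K\ge1$. Take $K$ near $|H|^{1/2}N_1^{-1/4}$. If that number is below $1$, the claim is trivial. ∎

## 8. Proof of Theorem D

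Write $G=G_n$, $N=N_n$ and $d=d_n$. The category $\mathcal C_{\gamma^n}$ has invertible objects $g\in G$ and one further simple object $\rho$, of dimension $d$.

Choose an ordered one-vertex triangulation of $X$, dual to a branched standard spine [BP]. It has one more edge than it has tetrahedra. The invariant $Z^{\rm red}$ is the state sum [BW] of the product of the edge dimensions, the inverse theta values of the faces, and the $6j$-symbols of the tetrahedra.

We use the bases $1,U_g,S_g,T_g$ of [GRW, §5.2] and their duals, with $\operatorname{tr}(\mathrm{id}_\rho)=d$. We rescale $S_g$ and $S'_g$ by $\sqrt d$. Then a face has theta value $d$, unless its three edges are invertible, in which case the value is $1$.

Fix which edges are coloured $\rho$. We count powers of $\sqrt N$ by assigning *orders*. The factors $d$ and $\sqrt N$ and each summation over $G$ have order $1$. A Kronecker delta on $G$ has order $-1$, in accordance with $\delta(u)=N^{-1}\sum_b\langle u;b\rangle$. An expression of order $k$ built from these and from hypergeometric functions equals
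$$\pm\xi^nN_n^{k/2}S_n(f),\tag{11}$$
where $f$ is hypergeometric and $\xi$ is a power of $\varepsilon^{1/2}$.

Each edge has order $1$, since it carries either $d$ or a summation. A face $(\rho,\rho,\rho)$ carries $d^{-1}$ and a summation, so it has order $0$. Any other admissible face carries either $d^{-1}$ or, if all its edges are invertible, a delta. It has order $-1$.

In a tetrahedron, the invertible edges partition the four vertices into classes. The formulas of [GRW, §5.1 and Proposition 5.1] give the following shapes, for either orientation. Here $h$ is a hypergeometric function with zero shifts times a power of the root of unity $\mu_\gamma^n$, which we absorb into $\xi^n$.

| Partition | $6j$-symbol | Order | Faces of order $-1$ |
|---|---|---|---|
| $1+1+1+1$ | $dN^{-1/2}\,\delta\,h$ | $-1$ | $0$ |
| $2+1+1$ | $d\,\delta\,h$ or $dN^{-1/2}h$ | $0$ | $2$ |
| $2+2$ or $3+1$ | $d\,h$ | $1$ | $4$ |
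| $4$ | $1$ | $0$ | $4$ |

Give each tetrahedron half the order of each of its faces. Its total is then $-1$ in the first three rows and $-2$ in the last. Let $X'$ be the subcomplex of simplices all of whose edges are invertible, and suppose that it has $n_2$ faces and $n_3$ tetrahedra. The total order is $1-n_3$.

Suppose that $X'\ne X$. Then the boundary map $\partial_3$ of $X'$ is injective. So the lattice spanned by the $n_2$ face relations has rank at most $n_2-n_3$. Replace the $n_2$ face deltas by the deltas of a basis of this lattice. The sum is unchanged, and its order becomes at least $1$.

By (11) and Theorem A, this contribution is $\varepsilon^{n/2}-\varepsilon^{-n/2}$ times a power sum of Weil units. It has equally many positive and negative terms, and their number can be taken independent of $\gamma$.

If $X'=X$, the contribution is the number of $G$-valued 1-cocycles, which is $|\operatorname{Hom}(H_1(X,\mathbb Z),G_n)|$. Each summand $\mathbb Z$ of $H_1$ gives a factor $\varepsilon^n-2+\varepsilon^{-n}$. Each summand $\mathbb Z/k$ gives the number of fixed points of $\varepsilon^n$ on $k^{-1}L/L$, which is a sum of the $n$-th powers of $k^2$ roots of unity. Adding all the contributions proves both assertions. ∎

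The last assertion of Theorem D explains the signed counts found in [GRW]: $p^2$ for the lens spaces $L(p,1)$, $1$ for the Poincaré sphere, and $0$ for $S^1\times\Sigma_g$.
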